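\documentclass[a4paper]{article}

\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rd}{{\mathbb{R}^d}}
\newcommand{\D}{\partial_t^\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Smoothness of the free boundary for the\\ time-fractional Porous-Medium Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

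\maketitle

\begin{abstract}
We develop a regularity theory for the free boundary of the time-fractional Porous-Medium Equation $\D u=\Delta u^m$, for all $d\ge1$, $m>1$ and $\alpha\in(0,1)$. The initial datum is only assumed to be non-negative, bounded and compactly supported. Outside the initial support the arrival time of the front is locally Lipschitz, and it is $C^\infty$ near every point where it has a non-zero gradient. After a finite time the whole free boundary is a $C^\infty$ hypersurface. In one dimension each outer interface is $C^\infty$ as soon as it has left the initial support. Near regular points $u^{(m-1)/(2-\alpha)}$ is smooth up to the free boundary, which moves according to a fractional Darcy law.
\end{abstract}

\section{Introduction and main results}

In this paper we study the free boundary of non-negative solutions to the Cauchy problem
\begin{equation}\label{eq:main}
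\D u=\Delta u^m \quad\text{in }(0,\infty)\times\Rd,\qquad u(0,\cdot)=u_0,
\end{equation}
where $d\ge1$, $m>1$ and $\alpha\in(0,1)$. We extend $u$ by $u_0$ for $t\le0$, so that the Caputo derivative takes the form
\begin{equation}\label{eq:Caputo}
\D w(t)=c_\alpha\int_{-\infty}^t\frac{w(t)-w(s)}{(t-s)^{1+\alpha}}\,ds,\qquad c_\alpha=\frac{\alpha}{\Gamma(1-\alpha)}.
\end{equation}
Our only assumption on the datum is
\begin{equation}\label{eq:data}
0\le u_0\in L^\infty(\Rd),\qquad K\coloneqq\supp u_0\text{ is compact and non-empty}.
\end{equation}
There is exactly one bounded solution whose support stays bounded on bounded time intervals (see \Cref{lem:approx}). In $\Omega\coloneqq\Rd\setminus K$ we describe its free boundary $\Sigma(t)$ through the \emph{arrival time}
\begin{equation}\label{eq:T}
T(x)=\sup\{t: u=0\text{ a.e.\ in }(-\infty,t)\times B_r(x)\text{ for some }r>0\},\qquad \Sigma(t)=\{x\in\Omega:T(x)=t\}.
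\end{equation}
We ask how regular $T$ is, how $u$ vanishes at $\Sigma(t)$, and which law moves the front.

\medskip

For $\alpha=1$ these questions are central to the theory of the Porous-Medium Equation. Caffarelli and Friedman \cite{CF} proved that the free boundary is H\"older continuous. For large times, Caffarelli, V\'azquez and Wolanski \cite{CVW} proved that it is Lipschitz. For non-degenerate data, Caffarelli and Wolanski \cite{CW} then obtained $C^{1,\beta}$ regularity and Koch \cite{Koch} obtained $C^\infty$ regularity. Kienzler, Koch and V\'azquez \cite{KKV} showed that flat solutions are smooth, and so removed the non-degeneracy assumption. In one dimension the interface is smooth, and even analytic, after the waiting time \cite{AV,Angenent}. Singularities do appear when holes close \cite{AG}. See also \cite{DH} for short times, and the recent work \cite{LWZ}.

\medskip

For $\alpha\in(0,1)$, well-posedness has been studied in \cite{Akagi,WWZ,BGI} and, for integrable data in $\Rd$, in \cite{KK}. Bonforte, Gualdani and Ibarrondo \cite{BGI} proved that $t^{\alpha/(m-1)}u$ is non-decreasing in time, which is the analogue of the B\'enilan--Crandall estimate. Finite propagation is discussed by Allen, Caffarelli and Vasseur \cite{ACV} in their work on the model with fractional pressure.

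\medskip

As far as we know, precise information on the fronts of \eqref{eq:main} is available only for self-similar solutions, where the shape of the front is fixed in advance. They were constructed on the half-line in \cite{PS}, on the line in \cite{COPS}, and in every dimension by G\'omez-Castro, P\l{}ociniczak and V\'azquez \cite{GPV}. The last paper, which is our starting point, shows that the profile vanishes like the power $(2-\alpha)/(m-1)$ of the distance to the front and computes the constant. We are not aware of any regularity result for the free boundary of a general solution, even for $d=1$. The classical proofs do not carry over. There is no chain rule for $\D$, hence no closed equation for the pressure, and no estimate of Aronson--B\'enilan type is known to us. Moreover, the problem cannot be restarted at a positive time.

\paragraph{Outline of main results.}
For all $d\ge1$, $m>1$, $\alpha\in(0,1)$ and all data satisfying \eqref{eq:data} we prove the following.
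\begin{itemize}
\item \textbf{Lipschitz continuity} of the arrival time, from a differential Harnack inequality.
\item \textbf{Smoothness at regular points}, which form an open and dense set, with the exact behaviour of $u$ and a \textbf{fractional Darcy law}.
\item \textbf{Smoothness of the whole free boundary} after a finite time. For $d=1$ the outer interfaces are smooth after their waiting times.
\item \textbf{Flatness implies smoothness} for local solutions.
\item \textbf{Rigidity of travelling waves} among entire solutions with a non-degenerate Lipschitz front (\Cref{thm:liouville}).
\end{itemize}

\paragraph{Notation.}
We set
\[
k=\frac{\alpha}{m-1},\qquad \gamma=\frac{2-\alpha}{m-1},\qquad \kappa=\frac{\Gamma(\gamma+1)}{\Gamma(\gamma+3-\alpha)},\qquad\text{so that}\quad m\gamma-2=\gamma-\alpha .
\]
We write $\cN u=\D u-\Delta u^m$, $\tau_su(t,x)=u(t+s,x)$, $Q_r=(-r,0)\times B_r$, $\cC_r=(-\infty,r)\times B_r$ and $\cC_r(z)=z+\cC_r$. For every real $\sigma$, the symbol $\rho_+^\sigma$ means $\rho^\sigma$ if $\rho>0$ and $0$ otherwise. The fractional integral is $I_\sigma f(t)=\Gamma(\sigma)^{-1}\int_{-\infty}^t(t-s)^{\sigma-1}f(s)\,ds$. All constants may depend on $d,m,\alpha$.

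\subsection{Lipschitz continuity of the arrival time}

The estimate of \cite{BGI} says that $t\partial_tu+ku\ge0$. Outside $K$ this quantity controls the gradient.

\begin{theorem}\label{thm:lipschitz}
Assume \eqref{eq:data}. For every $S>0$ and every open set $E\Subset\Omega$ there is $C>0$ such that
\begin{equation}\label{eq:harnack}
u+|\nabla u|\le C\,(t\partial_tu+ku)\qquad\text{in }(0,S)\times E
\end{equation}
in the sense of measures. The arrival time is positive and locally Lipschitz in $\Omega$. It is bounded on bounded subsets of $\Omega$ and has no local minima.
\end{theorem}

The proof is given in \Cref{sec:lipschitz}.

\subsection{Regular points and the fractional Darcy law}

We define the regular set by
\[
\cR=\{x\in\Omega: T\text{ is differentiable at }x\text{ and }\nabla T(x)\ne0\}.
\]

\begin{theorem}\label{thm:regular}
Assume \eqref{eq:data}. Then:
\begin{enumerate}
\item $\cR$ is open and dense in $\Omega$, and $T\in C^\infty(\cR)$.
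\item For every $x_0\in\cR$ there is a positive $C^\infty$ function $F$ such that, near $(T(x_0),x_0)$,
\begin{equation}\label{eq:structure}
u(t,x)=F(t,x)\,(t-T(x))_+^\gamma,\qquad F(T(x),x)^{m-1}\,|\nabla T(x)|^2=\kappa .
\end{equation}
\item For almost every $t>0$ we have $\mathcal H^{d-1}(\Sigma(t)\setminus\cR)=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The normal speed of the front is $1/|\nabla T|$. Hence \eqref{eq:structure} says that, at a regular point $x_0\in\Sigma(t)$,
\begin{equation}\label{eq:darcy}
(\text{speed})^\alpha=\frac1\kappa\,\lim_{\substack{x\to x_0\\ T(x)<t}}\frac{u(t,x)^{m-1}}{\dist(x,\Sigma(t))^{2-\alpha}} .
\end{equation}
For $\alpha=1$ we have $\kappa=(m-1)/m$ and this is Darcy's law. For a self-similar front, \eqref{eq:darcy} gives the constant found in \cite{GPV}.
\end{remark}

\subsection{Smoothness of the whole free boundary}

Singular points do occur. For instance, if $u_0$ is even and $0\notin K$, then $T$ is even and $0\notin\cR$. Our main result is that they disappear after a finite time.

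\begin{theorem}\label{thm:eventual}
Assume \eqref{eq:data}.
\begin{enumerate}
\item Let $K\subset B_R$ and $t_R=\sup_{\overline{B_R}\setminus K}T<\infty$. Then $\{T>t_R\}\subset\cR$. For $t>t_R$,
\[
\partial\supp u(t)=\Sigma(t)=\{\mathsf r(t,\omega)\,\omega:|\omega|=1\},
\]
where $\mathsf r\in C^\infty((t_R,\infty)\times\partial B_1)$ and $\partial_t\mathsf r>0$.
\item If $d=1$, every point outside the convex hull of $K$ belongs to $\cR$.
\end{enumerate}
\end{theorem}

\Cref{thm:regular,thm:eventual} are proved in \Cref{sec:regular}.

\subsection{Flat solutions}

When the memory in \eqref{eq:Caputo} extends to $t=-\infty$, the equation $\cN u=0$ has the travelling waves
\begin{equation}\label{eq:tw}
\cW_\xi(t,x)=\big(\kappa|\xi|^{-2}\big)^{\frac1{m-1}}(t-\xi\cdot x)_+^\gamma,\qquad \xi\in\Rd\setminus\{0\}.
\end{equation}
We write $\cW=\cW_{e_d}$. The previous two theorems rest on the following local result, proved in \Cref{sec:flat}. Local solutions are defined in \Cref{sec:notion}.

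\begin{theorem}\label{thm:flat}
There is $\eps_*=\eps_*(d,m,\alpha)>0$ with the following property. Let $u$ be a solution in $\cC_1$ such that $\tau_{-\eps_*}\cW\le u\le\tau_{\eps_*}\cW$ in $\cC_1$. Then its arrival time belongs to $C^\infty(B_{1/2})$, and \eqref{eq:structure} holds near $(T(x_0),x_0)$ for every $x_0\in B_{1/2}$, with $F$ positive and $C^\infty$.
\end{theorem}

\begin{remark}
Several of our tools adapt known ideas. The proof of \eqref{eq:harnack} is a Bernstein argument, and is an infinitesimal version of Caffarelli's suprema over balls of variable radius \cite{Caffarelli}. Generators of scalings were used to control the speed in \cite{CVW}. Carrying an interior gain to the free boundary is the strategy of \cite{Caffarelli,CW}, and our compactness argument follows Savin \cite{Savin} and De~Silva \cite{DeSilva}.

The memory enters as an advantage in two places. Multiplying a positive solution of the linearised equation by an increasing function of time creates a positive source, and this source absorbs the errors due to localisation in \Cref{sec:lipschitz}. In \Cref{sec:harnack}, the past of a non-negative supersolution acts as a source at all later times.
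\end{remark}

\section{Weak formulation and comparison}

\subsection{Notion of solution}\label{sec:notion}

A function $w$ on $(-\infty,S)\times O$ is \emph{admissible} if the following holds on each set $(-\infty,S')\times O'$ with $S'<S$ and $O'\Subset O$: it is bounded, it is independent of $t$ for $t$ sufficiently negative, and the integral in \eqref{eq:Caputo}, taken with $|w(t)-w(s)|$, is an integrable function of $(t,x)$. Uniformly bounded variation in $t$ is enough for the last condition. If $w$ is independent of $t$ for $t\le t_1$, then $\D w=\partial_tI_{1-\alpha}(w-w(t_1))$ in distributions. We use this formula as the definition when $w$ is only locally integrable.

An admissible $u\ge0$ is a \emph{solution} (subsolution, supersolution) in $(t_1,S)\times O$, where $t_1\ge-\infty$, if $\Delta u^m\in L^1_{loc}$ and $\cN u=0$ ($\le0$, $\ge0$) in this set. If $u$ is a solution, so are its translates and rotations, and so is
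\begin{equation}\label{eq:scaling}
A\,u(Bt,Lx)\qquad\text{whenever }A^{m-1}L^2=B^\alpha .
\end{equation}
By \emph{rescaling by $r$ at $z_0=(t_0,x_0)$} we mean passing to $r^{-\gamma}u(t_0+rt,x_0+rx)$. We will use the identities
\begin{gather}
\D t_+^\sigma=\frac{\Gamma(\sigma+1)}{\Gamma(\sigma+1-\alpha)}\,t_+^{\sigma-\alpha}\qquad(\sigma>0),\label{eq:power}\\
\D(\eta w)=\eta\,\D w+c_\alpha\int_{-\infty}^t\frac{\eta(t)-\eta(s)}{(t-s)^{1+\alpha}}\,w(s)\,ds\qquad(\eta=\eta(t)),\label{eq:product}\\
\cN(Au)=A^m\cN u-A(A^{m-1}-1)\,\D u\qquad(A>0).\label{eq:amplitude}
\end{gather}
The first one shows that \eqref{eq:tw} are solutions.

\subsection{Comparison and two barriers}

\begin{lemma}\label{lem:comparison}
Let $O\Subset O'$, with $O$ Lipschitz. Let $w$ be admissible in $(-\infty,S)\times O'$, and let $W$ be locally bounded in $(t_1,S)\times O'$ with $\Delta W\in L^1_{loc}$. Assume that $w$ and $W$ have the same sign and $\D w\le\Delta W$ in $(t_1,S)\times O$. If $w\le0$ in $(-\infty,t_1]\times O$ and $W\le0$ on $(t_1,S)\times\partial O$, then $w\le0$ in $(t_1,S)\times O$.
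\end{lemma}

\begin{proof}
A bounded function with integrable Laplacian belongs to $H^1_{loc}$, so $W_+(t)\in H^1_0(O)$ for a.e.\ $t$. Testing with $\min\{W_+/\delta,1\}$ and letting $\delta\to0$ gives $\int_{O\cap\{W>0\}}\Delta W\,dx\le0$. By \eqref{eq:Caputo}, $\D w_+\le\chi_{\{w>0\}}\D w$. Integrating in $x$ and $t$ we get $\int_OI_{1-\alpha}w_+\,dx\le0$.
\end{proof}

We apply this lemma either with $w=u_1-u_2$ and $W=u_1^m-u_2^m$, or with $W=aw$ and $a>0$.

\begin{lemma}\label{lem:barriers}
There are constants $c_*>0$ and $C_N>0$, for $N>1$, such that the following holds. Let $I=(t_1,t_1+\theta)$.
\begin{enumerate}
\item[(i)] Let $u$ be a solution in $I\times B_{2r}$, with $u\le\delta$ for $t\le t_1$ and $u\le M$ for $t\in I$. If $\theta^\alpha M^{m-1}\le c_*r^2$, then $u\le2\delta$ in $I\times B_r$. The value $\delta=0$ is allowed.
\item[(ii)] Let $u$ be a solution in $I\times B_{3Nr}$, with $u\ge\mu$ in $I\times B_{2r}$. If $\theta^\alpha\mu^{m-1}\ge C_Nr^2$, then $u$ is bounded below by a positive constant in $B_{Nr}$ for $t$ close to $t_1+\theta$.
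\end{enumerate}
\end{lemma}

\begin{proof}
Take $t_1=0$. For (i), let $y\in B_r$, $\delta'>\delta$ and $h=(\delta'^{\,m-1}+M^{m-1}r^{-2}|x-y|^2)^{1/(m-1)}$. Then $\Delta h^m\le CM^{m-1}r^{-2}h$. By \eqref{eq:power}, $(1+\theta^{-\alpha}t_+^\alpha)h(x)$ is a supersolution for $t\in I$ if $c_*$ is small. It lies above $u$ in $B_r(y)$ by \Cref{lem:comparison}. We let $y$ run over a dense set and $\delta'\to\delta$.

For (ii), we may assume $r=\mu=1$ by \eqref{eq:scaling}. Let $h=1-|x|^{-d}$ and $\rho=(1-(2N)^{-d})t/\theta-h(x)$. In the annulus $1<|x|<2N$ we have $\Delta h\le0$ and $|\nabla h|\ge c_N>0$. Therefore
\[
\cN(\rho_+^\gamma)\le\big(C\theta^{-\alpha}-m\gamma(m\gamma-1)c_N^2\big)\rho_+^{\gamma-\alpha}\le0
\]
if $\theta$ is large. \Cref{lem:comparison} gives $u\ge\rho_+^\gamma$ in the annulus for $t\in I$.
\end{proof}

\subsection{Estimates where the solution is positive}

We use two results on the linear equation $\D w=\dv(a\nabla w)+f$, where $\Lambda^{-1}\le a(t,x)\le\Lambda$.

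\begin{enumerate}
\item[(Z)] (Zacher \cite{Zacher13}.) Let $w$ be a bounded weak solution in $(0,S)\times B_1$, with $\nabla w\in L^2$, bounded initial datum and bounded $f$. Then $w$ is H\"older continuous on every subset at positive distance from the parabolic boundary. The exponent and the norm depend only on $\Lambda$, $S$, the subset, and the $L^\infty$ norms of $w$, $f$ and the datum.

\item[(DK)] (Dong and Kim \cite{DK}.) For $1<p<\infty$, let $X_p$ be the space of $w\in L^p(0,S;W^{1,p}(\Rd))$, extended by zero for $t<0$, such that $\D w\in L^p(-\infty,S;W^{-1,p}(\Rd))$. If $a$ is uniformly continuous, then for each $f\in L^p(0,S;W^{-1,p}(\Rd))$ there is a unique solution $w\in X_p$, and $\|w\|_{X_p}\le C\|f\|$. The constant depends only on $p$, $S$, $\Lambda$ and the modulus of continuity of $a$.
\end{enumerate}

The solution in (DK) does not depend on $p$, by the method of continuity in the intersection of two such spaces. From now on we fix $p>d+2/\alpha$. Then $X_p\subset C^{\beta_0}([0,S]\times\Rd)$ for some $\beta_0\in(0,1)$. Indeed, let $w_r$ be the difference of the spatial mollifications of $w$ at scales $r$ and $2r$, and let $\|w\|_{X_p}\le1$. The norms of $w_r$ and $\D w_r$ in $L^p_tL^\infty_x$ are at most $Cr^{1-d/p}$ and $Cr^{-1-d/p}$. The second bound controls the $C^{\alpha-1/p}$ norm of $w_r$ in time. Averaging over time intervals of length $r^{2/\alpha}$ gives $|w_r|+r|\nabla w_r|\le Cr^{1-(d+2/\alpha)/p}$, and we sum over dyadic $r$.

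\begin{lemma}\label{lem:interior}
Let $0<r<1$.
\begin{enumerate}
\item[(i)] Let $w$ be bounded, with $\nabla w\in L^2_{loc}(Q_1)$ and $\D w=\Delta(aw)+\dv g+f$ in $Q_1$. Assume that $a\ge\Lambda^{-1}$ and $\|a\|_{C^{\beta_0}}+\|\nabla a\|_{L^p}\le\Lambda$ in $Q_1$. Then
\[
\|w\|_{C^{\beta_0}(Q_r)}+\|\nabla w\|_{L^p(Q_r)}\le C(\Lambda,r)\Big(\sup_{Q_1}|w|+\sup_{B_1}\int_{-\infty}^{-1}\frac{|w(s,\cdot)|}{|s|^{1+\alpha}}\,ds+\|g\|_{L^p(Q_1)}+\|f\|_{L^p(Q_1)}\Big).
\]
\item[(ii)] Let $u$ be a solution in $Q_1$, with $u\le\Lambda$ in $(-\infty,0)\times B_1$ and $u\ge\Lambda^{-1}$ in $Q_1$. Then $u\in C^1(Q_1)$ and $|\partial_t^ju|+|\nabla\partial_t^ju|\le C(\Lambda,r,j)$ in $Q_r$ for all $j\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\zeta$ be a product of cut-off functions in $t$ and in $x$, equal to one in $Q_r$ and vanishing near the parabolic boundary of $Q_1$. Then
\[
\D(\zeta w)-\dv(a\nabla(\zeta w))=\dv(\zeta w\nabla a-2aw\nabla\zeta+\zeta g)+aw\Delta\zeta-g\cdot\nabla\zeta+\zeta f+f_1 ,
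\]
where $f_1$ comes from the integral in \eqref{eq:product}. It is bounded by the first two terms on the right of the estimate. After a translation in time, $\zeta w\in X_2$, and we apply (DK).

(ii) We shrink the cylinder at each step. Let $a=mu^{m-1}$. By \eqref{eq:product} and (Z), applied to $u$ times a cut-off in time, $u$ is H\"older continuous. Since
\[
\zeta\Delta u^m=\dv(a\nabla(\zeta u))-(m+1)\dv(u^m\nabla\zeta)+u^m\Delta\zeta ,
\]
(DK) bounds $u$ in $C^{\beta_0}$ and $\nabla u$ in $L^p$.

Assume that $\partial_t^iu$ is bounded in $C^{\beta_0}$ and $\nabla\partial_t^iu$ in $L^p$ for $i\le j$, and that $\partial_t^ju$ is $\sigma$-H\"older in time, with $\sigma\le1$. Let $\eta(t)$ be a cut-off supported where these bounds hold. In a smaller cylinder $\D(\eta u)=\Delta u^m+f_2$, and all time derivatives of $f_2$ are bounded, by \eqref{eq:product}. Let $\delta_h=1-\tau_{-h}$. The function $w=h^{-\sigma}\delta_h\partial_t^j(\eta u)$ is bounded at all past times, uniformly in $h$. In the smaller cylinder,
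\[
h^{-\sigma}\delta_h\partial_t^ju^m=a_hw+R_h .
\]
For $j=0$ we take $a_h=m\int_0^1(su+(1-s)\tau_{-h}u)^{m-1}ds$ and $R_h=0$. For $j\ge1$ we take $a_h=a$. Then the differences in $R_h$ fall only on $\partial_t^iu$ with $i<j$, so $\nabla R_h$ is bounded in $L^p$. By (i), $w$ is bounded in $C^{\beta_0}$ and $\nabla w$ in $L^p$. By the lemma on incremental quotients \cite[Lemma 5.6]{CC}, this raises $\sigma$ by a fixed amount until $\sigma=1$. One more application gives the bounds for $j+1$.

Finally, $\Delta\partial_t^ju^m=\D\partial_t^j(\eta u)-\partial_t^jf_2$ is bounded. Elliptic estimates give the bound on the gradient and its continuity.
\end{proof}

\subsection{Approximation of the Cauchy problem}

Let $u_{0,n}=u_0*\varrho_n+1/n$, where $\varrho_n$ is a mollifier supported in $B_{1/n}$. For a smooth positive solution $u$ we consider the linearised operator and the generators of \eqref{eq:scaling},
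\[
\cL w=\D w-\Delta(mu^{m-1}w),\qquad Z=t\partial_tu+ku,\qquad Y=\tfrac2{m-1}u-x\cdot\nabla u .
\]
In particular, $Z=ku(0,\cdot)$ for $t\le0$. For $t>0$ we have
\begin{equation}\label{eq:generators}
\cL Z=\cL Y=\cL\,\partial_iu=0,\qquad \cL u=-(m-1)\,\D u .
\end{equation}

\begin{lemma}\label{lem:approx}
There is a solution $u_n$ with datum $u_{0,n}$ that has the following properties for every $S>0$.
\begin{enumerate}
\item[(i)] $1/n\le u_n\le\|u_0\|_\infty+1$. All the functions $(t\partial_t)^j\partial_x^\nu(u_n-1/n)$ are continuous in $[0,S]\times\Rd$ and tend to zero as $|x|\to\infty$.
\item[(ii)] $Z_n=t\partial_tu_n+ku_n>0$. If $|e|=1$, then $e\cdot\nabla u_n\le0$ wherever $e\cdot x>\max_{y\in K}e\cdot y+1/n$.
\item[(iii)] $u_n\to u$ in $L^1_{loc}$, where $u$ is a solution of \eqref{eq:main} and $u(t,x)=0$ if $\dist(x,K)>Ct^{\alpha/2}$. It is the only non-negative distributional solution in $(L^\infty\cap L^2)((0,S)\times\Rd)$.
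\end{enumerate}
\end{lemma}

\begin{proof}
(i) As in \cite{Zacher12}, we combine (Z) with the linear theory. For $s\in[0,1]$ let $g_s=s\,u_0*\varrho_n+1/n$. We look for $u=g_s+w$, with $w\in X_p$ and $\inf u>0$. The map $w\mapsto\D w-\Delta(g_s+w)^m$ is smooth from this open subset of $X_p$ to $L^p(0,S;W^{-1,p})$. Its derivative is
\[
\dot w\mapsto\D\dot w-\dv(a\nabla\dot w)-\dv(\dot w\nabla a),\qquad a=mu^{m-1}.
\]
This is an isomorphism. Indeed, $\|\dot w\nabla a\|_{L^p}^p\le\int\|\dot w(t)\|_\infty^p\|\nabla a(t)\|_p^p\,dt$, so the last term is absorbed in (DK) by Gronwall's lemma.

Hence the set of $s$ for which there is a solution is open, and it contains $0$. Moreover, the solution $\lambda^ku(\lambda t,x+y)$, whose datum is $\lambda^kg_s(\cdot+y)$, depends smoothly on $(\lambda,y)$ by the implicit function theorem. This is the parameter trick of \cite{Angenent}. It gives the regularity in (i), and also \eqref{eq:generators}. Evaluating the equation at an extremum gives $\inf g_s\le u\le\sup g_s$. For $t>-1$ we have $\cN u=-\chi_{\{t<0\}}\Delta g_s^m$, so (Z) gives a modulus of continuity that is uniform in $s$. Then (DK) bounds $w$ in $X_p$, and the set of $s$ is also closed.

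(ii) We have $Z_n\ge k/n$ for $t\le0$, and $Z_n\to k/n$ as $|x|\to\infty$. At a first zero of $Z_n$ we would have $\cL Z_n<0$. So $Z_n>0$. Let $x^*$ be the reflection of $x$ in a hyperplane $\{e\cdot x=l\}$ with $l>\max_Ke\cdot y+1/n$. For $\lambda>1$, \Cref{lem:comparison} in large half-balls gives $u_n(t,x)\le\lambda^ku_n(\lambda t,x^*)$ when $e\cdot x>l$. We let $\lambda\to1$.

(iii) Since $t^ku_n$ is monotone and $u_n$ is bounded, $\int_{-\infty}^S|u_n-\tau_{-h}u_n|\,dt\le Ch(1+|\log h|)$ for $h\le 1$. Hence $\Delta u_n^m=\D u_n$ is bounded in $L^1_{loc}$, and $\nabla u_n^m$ is bounded in $L^2_{loc}$. A subsequence converges a.e.\ to an admissible solution. \Cref{lem:barriers}(i) with $\delta=1/n$ gives the bound on its support.

For uniqueness we use a variant of the argument of \cite{BC}. Let $w$ be the difference of two solutions and $W$ the difference of their $m$-th powers. The Fourier transform in $x$ gives $\widehat w=-|\xi|^2I_\alpha\widehat W$. Since $I_\alpha$ is a positive operator in $L^2(0,S)$, we get $\iint wW\le0$, so $w=0$.
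\end{proof}

Since $u=0$ in $(-\infty,0]\times\Omega$, the function $u$ is a solution in all of $\mathbb R\times\Omega$.

\section{A differential Harnack inequality. Proof of \Cref{thm:lipschitz}}\label{sec:lipschitz}

Fix $S>0$ and a ball $B=B_r(x_0)$ with $\overline{B_{3r}(x_0)}\subset\Omega$. We first work with $u=u_n$ for large $n$, and write $v=u^m$. The constants do not depend on $n$. By \Cref{lem:barriers}(i) there is $t_1>0$ such that
\begin{equation}\label{eq:early}
1/n\le u\le2/n\qquad\text{in }(-\infty,t_1]\times B .
\end{equation}
Let $0<t\le S$ and $x\in B$. Since $t^ku$ is increasing, \eqref{eq:early} gives $u(s)\le Cu(t)$ for all $s\le t$. For $t/2<s<t$ we also have $u(s)-u(t)\le C\frac{t-s}{t}u(t)$. Therefore
\begin{equation}\label{eq:lower laplacian}
\Delta v=\D u\ge-Ct^{-\alpha}u .
\end{equation}

\paragraph{A strict supersolution.}
Integrating $\partial_t(t^ku)=t^{k-1}Z$ from $t_1$ and using \eqref{eq:early}, we get $u(t)\le2/n+C\int_0^tZ\,ds$. Let $\lambda(t)=1$ for $t\le0$ and $\lambda(t)=2+t$ for $t>0$. Recall that $Z>0$, and that $Z=k/n$ in $B$ for $t\le0$. By \eqref{eq:product} and \eqref{eq:generators},
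\begin{equation}\label{eq:strict}
\cL(\lambda Z)=c_\alpha\int_{-\infty}^t\frac{\lambda(t)-\lambda(s)}{(t-s)^{1+\alpha}}Z(s)\,ds\ge c\,t^{-\alpha}\Big(\frac1n+\int_0^tZ\,ds\Big)\ge c\,t^{-\alpha}u .
\end{equation}

\paragraph{The gradient term.}
Let $\zeta\in C_c^\infty(B)$, with $0\le\zeta\le1$ and $\zeta=1$ in $B'=B_{r/2}(x_0)$. At a point where $\nabla v\ne0$, choose coordinates so that $\nabla v$ is a positive multiple of $e_d$, and let $H^2=\sum_{j<d}\sum_{i\le d}(\partial_{ij}v)^2$. At this point
\[
\Delta|\nabla v|=\partial_d\Delta v+\frac{H^2}{|\nabla v|},\qquad \big|\nabla|\nabla v|\big|\le|\Delta v|+CH,\qquad \D|\nabla u|\le\D\partial_du=\partial_d\Delta v .
\]
The second inequality uses $\partial_{dd}v=\Delta v-\sum_{j<d}\partial_{jj}v$, and the third follows from \eqref{eq:Caputo}. Since $mu^{m-1}|\nabla u|=|\nabla v|$, Young's inequality gives
\begin{equation}\label{eq:gradient term}
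\cL(\zeta^3|\nabla u|)\le-\zeta^3\frac{H^2}{|\nabla v|}+C\zeta^2(|\Delta v|+H)+C\zeta|\nabla v|\le C_0\zeta^2|\Delta v|+C_0\zeta|\nabla v| .
\end{equation}

\paragraph{A correction of order zero.}
Let $f(u)=u+u^m$, so that $mu^{m-1}f(u)=g(v)\coloneqq m(v+v^{2-1/m})$. We have
\[
g'(v)=f'(u)+(m-1)(1+u^{m-1}),\qquad g''(v)=c_m/u,\qquad c_m=(2m-1)(m-1)/m .
\]
By convexity, $\D f(u)\le f'(u)\D u=f'(u)\Delta v$. Since $u$ is bounded,
\begin{equation}\label{eq:correction}
\cL(\zeta^2f(u))\le-(m-1)(1+u^{m-1})\zeta^2\Delta v-c_m\zeta^2\frac{|\nabla v|^2}{u}+C\zeta|\nabla v|+Cu .
\end{equation}
Let $A=C_0/(m-1)$ and $\Theta=\zeta^3|\nabla u|+A\zeta^2f(u)$. We add \eqref{eq:gradient term} to $A$ times \eqref{eq:correction}, and use $C\zeta|\nabla v|\le Ac_m\zeta^2|\nabla v|^2/u+C'u$. With \eqref{eq:lower laplacian} we obtain
\begin{equation}\label{eq:Theta}
\cL\Theta\le C(\Delta v)_-+Cu\le Ct^{-\alpha}u\qquad\text{where }\nabla u\neq0 .
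\end{equation}
The function $A\zeta^2f(u)$ satisfies the same bound everywhere.

\paragraph{Proof of \eqref{eq:harnack}.}
Let $M$ be the supremum of $\Theta/(\lambda Z)$ in $(-\infty,S]\times B$. For $t\le0$ we have $u=1/n$, so the quotient is at most a constant $M_0$ there. Assume that $M>M_0$. Then the supremum is attained at a point with $t>0$ and $\zeta>0$. If $\nabla u=0$ at this point, we replace $\Theta$ by the smaller function $A\zeta^2f(u)$. The function $M\lambda Z-\Theta$ is non-negative, and it is smooth near the point and vanishes there. So $\cL(M\lambda Z-\Theta)\le0$ at this point. By \eqref{eq:strict} and \eqref{eq:Theta}, $M\le C$. Hence $u_n+|\nabla u_n|\le CZ_n$ in $(0,S)\times B'$, and \eqref{eq:harnack} follows as $n\to\infty$.

\paragraph{Lipschitz continuity.}
From now on $u$ is the solution of \eqref{eq:main}. Integrating the last inequality along segments, we find $\ell>0$ such that
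\begin{equation}\label{eq:cone}
t^ku(t,x)\le t'^{\,k}u(t',x')\qquad\text{if }x,x'\in B'\text{ and }0<t\le t+\ell|x-x'|\le t'\le S .
\end{equation}
This holds everywhere for $u_n$, and outside a null set for $u$. It follows that $T(x')\le T(x)+\ell|x-x'|$ whenever the right-hand side is less than $S$. It also follows that $u$ is locally bounded below in $\{t>T(x)\}$, so it is $C^1$ there by \Cref{lem:interior}. \Cref{lem:barriers}(i) with $\delta=0$ shows that $T>0$ and that $T$ has no finite local minimum.

\paragraph{The arrival time is finite.}
Let $K\subset B_R$ and $x_0\in B_R\setminus K$. The function $V=I_\alpha(\chi_{\{t>0\}}u^m)$ is non-negative and satisfies
\begin{equation}\label{eq:baiocchi}
\Delta V(t)=u(t)-u_0 .
\end{equation}
For $t<T(x_0)$ it vanishes near $x_0$, so the elliptic Harnack inequality gives $V(t)\le C$ in $B_{3R}(x_0)$, with $C$ independent of $t$ and $x_0$. The monotonicity of $t^ku$ gives $V(2t)\ge ct^\alpha u(t)^m$. Hence $u(t)\le Ct^{-\alpha/m}$ in $B_{3R}(x_0)$ if $2t<T(x_0)$. With the Green function $G$ of this ball we get
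\[
0=V(t,x_0)\ge\int G(x_0,y)\,(u_0(y)-u(t,y))\,dy\ge c\|u_0\|_{L^1}-Ct^{-\alpha/m}.
\]
Thus $T$ is bounded in $B_R\setminus K$. Since $S$ was arbitrary, the proof is complete. \qed

\paragraph{A lower bound at the free boundary.}
We will also need that, near every free boundary point in $\Omega$,
\begin{equation}\label{eq:nondegenerate}
u(t,x)\ge c\,(t-T(x))_+^\gamma .
\end{equation}
Let $\rho=t-T(x)>0$ be small and $r=\rho/(8\ell)$. In $B_{2r}(x)$ we have $u=0$ up to time $T(x)-\rho/4$, and by \eqref{eq:cone} we have $u\le Cu(t,x)$ up to time $T(x)+\rho/2$. If $\rho^\alpha u(t,x)^{m-1}\le c\rho^2$ with $c$ small, then \Cref{lem:barriers}(i) gives $u=0$ in $B_r(x)$ up to time $T(x)+\rho/2$. This contradicts \eqref{eq:T}.

\section{A Harnack inequality at the free boundary}\label{sec:harnack}

In this section we measure the distance between two solutions by a shift in time, and show that this shift is H\"older continuous up to the free boundary. Constants may depend on a parameter $\Lambda\ge1$.

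\subsection{Fronts}

A continuous function $\bar u$ on $\cC_2$ is a \emph{$\Lambda$-front} if there is a Lipschitz function $\bar T$ with
\[
\bar T(0)=0,\qquad|\nabla\bar T|\le\Lambda,\qquad\partial_d\bar T\ge\Lambda^{-1},
\]
such that, with $\rho=t-\bar T(x)$, we have $\bar u=0$ for $\rho\le0$ and
\begin{equation}\label{eq:front}
\partial_t\bar u\ge\Lambda^{-1}\rho^{\gamma-1},\qquad|\nabla_{t,x}\bar u|\le\Lambda\rho^{\gamma-1},\qquad|\nabla_{t,x}\partial_t\bar u|\le\Lambda\rho^{\gamma-2}\qquad\text{for }\rho>0 .
\end{equation}
It has \emph{defect $\delta$} if $|\cN\bar u|\le\delta\rho_+^{\gamma-\alpha}$ in the sense of distributions in $\cC_2$. Both notions are preserved by rescaling at a point of $\{\rho=0\}$.

By \eqref{eq:front}, $\D\bar u=I_{1-\alpha}\partial_t\bar u$ is comparable to $\rho_+^{\gamma-\alpha}$. The function $\partial_t\bar u^m$ is continuous across $\{\rho=0\}$, and its first derivatives are bounded by the integrable function $C\rho_+^{\gamma-\alpha}$. Let $\psi=\psi(x)$ be small in $C^2$, and let $\tilde u(t,x)=\bar u(t+\psi(x),x)$. This shift commutes with $\D$, and
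\[
\cN\tilde u=\big(\cN\bar u-2\nabla\psi\cdot\nabla\partial_t\bar u^m-|\nabla\psi|^2\partial_t^2\bar u^m-\Delta\psi\,\partial_t\bar u^m\big)(t+\psi(x),x).
\]
Hence $|\cN\tilde u|\le C(\delta+\|\nabla\psi\|_{C^1})\D\tilde u$ in $\cC_1$. By \eqref{eq:amplitude},
\begin{equation}\label{eq:perturbed}
\cN((1+\lambda)\tilde u)\le0\le\cN((1-\lambda)\tilde u)\qquad\text{if }\ C_1(\delta+\|\nabla\psi\|_{C^1})\le\lambda\le\tfrac12 .
\end{equation}
Near the free boundary, the factor $1\pm\lambda$ amounts to a shift much smaller than $\lambda$. Indeed, for small $\lambda$, \eqref{eq:front} gives
\begin{equation}\label{eq:cost}
(1+\lambda)\bar u(t,x)\le\bar u(t+C_2\lambda\rho_+,x),\qquad(1-\lambda)\bar u(t,x)\ge\bar u(t-C_2\lambda\rho_+,x).
\end{equation}

\subsection{Decay of the oscillation}

We begin with an interior positivity lemma.

\begin{lemma}\label{lem:positivity}
Let $O=\{h>0\}$ be an ellipsoid, where $1-h$ is a positive definite quadratic form in $x-y$, and let $0<t_1-t_2\le1$. Let $w\ge0$ be admissible. Assume that, near $[t_2,t_1]\times\overline O$, it is continuous and $\D w\ge\Delta(aw)\in L^1$, where $\Lambda^{-1}\le a\le\Lambda$ and $|\partial_ta|\le\Lambda$. If
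\[
\int_{t_2-2}^{t_2}w(s,x)\,ds\ge\mu\qquad\text{for }x\in O\cap B_r(y),
\]
then $w(t_1,\cdot)\ge c\mu h^N$ in $O$. The constants $c,N>0$ depend only on $\Lambda$, $r$, $t_1-t_2$ and the lengths of the axes of $O$.
\end{lemma}

\begin{proof}
Write $Lw=\D w-\Delta(aw)$. By \eqref{eq:product}, $L(\chi_{\{t>t_2\}}w)\ge c\mu\chi_{B_r(y)}$ in $(t_2,t_1)\times O$. Let $\Phi=h(x)-\frac{t_1-t}{t_1-t_2}$ and $\underline w=\Phi_+^N/a$, with $N\ge3$. This function vanishes for $t\le t_2$ and on $\partial O$. We have $|\partial_t\underline w|\le CN\Phi_+^{N-1}$. Since $\Phi$ increases with $t$, the same bound holds for $\D\underline w$. Hence, for large $N$,
\[
L\underline w\le N\Phi_+^{N-2}\big(C-(N-1)|\nabla h|^2\big)\le CN\chi_{B_r(y)} .
\]
We compare $\chi_{\{t>t_2\}}w$ with a small multiple of $\mu\underline w$ by \Cref{lem:comparison}.
\end{proof}

\begin{lemma}\label{lem:oscillation}
There are $r_0,\theta,\eps_0\in(0,\frac14)$, depending only on $\Lambda$, with the following property. Let $|s|\le\eps_0$ and $0<\eps\le\eps_0$. Let $\bar u$ be a $\Lambda$-front with defect $\eps_0\eps$, and let $u$ be a solution in $\cC_1$ with $\tau_s\bar u\le u\le\tau_{s+\eps}\bar u$. Then
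\[
\text{either}\quad u\ge\tau_{s+\theta\eps}\bar u\ \text{ in }\cC_{r_0},\qquad\text{or}\quad u\le\tau_{s+(1-\theta)\eps}\bar u\ \text{ in }\cC_{r_0}.
\]
\end{lemma}

\begin{proof}
Let $\delta=\eps_0\eps$. The constant $\eps_0$ is chosen last. By \eqref{eq:perturbed} and \eqref{eq:cost}, for a suitable $C$ the functions
\[
u_-=(1+C_1\delta)\,\tau_{s-C\delta}\bar u,\qquad u_+=(1-C_1\delta)\,\tau_{s+\eps+C\delta}\bar u
\]
are a subsolution and a supersolution, and $u_-\le\tau_s\bar u\le u\le\tau_{s+\eps}\bar u\le u_+$. On compact subsets of $\cC_1\cap\{\rho>0\}$, \Cref{lem:interior}(ii) bounds the Lipschitz norm of $u$ when $\eps_0$ is small. So both $w=u-u_-$ and $w=u_+-u$ satisfy there
\[
0\le\D w-\Delta(aw)\le C\delta ,
\]
with a coefficient $a$ that is Lipschitz and bounded below. Moreover $0\le w\le\tau_{s+2\eps}\bar u-\tau_{s-\eps}\bar u$ in $\cC_1$, so $\int_{-\infty}^1w\,dt\le C\eps$.

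\textbf{Gain in the interior.}
Let $y=-e_d/4$ and $t_*=-1/(8\Lambda)$, so that $\rho(t_*,y)\ge1/(8\Lambda)$. At $(t_*,y)$ we have $u_+-u_-\ge c\eps$. Hence one of the two functions $w$ is at least $c\eps/2$ at this point. Assume that it is $w=u-u_-$. By \Cref{lem:interior}(i), $w\ge c\eps/4$ in a neighbourhood of $(t_*,y)$ of fixed size.

Fix $r_1$ so small that $\Lambda r_1<|t_*|$ and that $\bar T$ decreases along the segment from $x_1$ to $2y-x_1$ whenever $|x_1|\le r_1$. For small $\sigma>0$ let
\[
G_\sigma=\{(t,x):|x|\le r_1,\ t\le r_1,\ \rho\ge\sigma\}.
\]
Given $(t_1,x_1)\in G_\sigma$, put $t_2=t_1-\sigma/4$ and $\sigma'=\sigma/(4\Lambda)$. Then $t_2>t_*$. Let $O$ be the ellipsoid centred at $y$ with semi-axis $|x_1-y|+\sigma'$ in the direction of $x_1-y$ and all other semi-axes equal to $\sigma'$. It lies within distance $2\sigma'$ of the segment, so $\rho\ge\sigma/4$ in $[t_2,t_1]\times O$. \Cref{lem:positivity} gives $w(t_1,x_1)\ge c(\sigma)\eps$. If $\eps_0$ is small depending on $\sigma$, we conclude from \eqref{eq:front} that
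\begin{equation}\label{eq:gain}
u\ge\tau_{s+c_\sigma\eps}\bar u\qquad\text{in }G_\sigma ,
\end{equation}
with $c_\sigma\in(0,1)$ independent of $\eps_0$.

\textbf{Gain at the free boundary.}
Fix $\psi\in C^\infty(\Rd)$ with $|\psi|\le1$, $\psi=1$ in $B_{r_1/2}$ and $\psi=-1$ near $\partial B_{r_1}$. By \eqref{eq:perturbed} there is $A$, independent of $\sigma$, such that
\[
\underline u(t,x)=(1+A\eta)\,\bar u(t+s+\eta\psi(x),x)
\]
is a subsolution whenever $\delta\le\eta\le\eps_0$. By \eqref{eq:cost},
\[
\underline u(t,x)\le\bar u\big(t+s+\eta\psi(x)+C_2A\eta\,(\rho+2\eps_0)_+,x\big).
\]
We fix $\sigma\le1/(2C_2A)$ and require $2\eps_0\le\sigma$. Then $\underline u\le\tau_s\bar u\le u$ wherever $\psi=-1$ and $\rho\le\sigma$. In $G_\sigma$ we have $\underline u\le\tau_{s+C\eta}\bar u$. So $\underline u\le u$ there by \eqref{eq:gain}, if $\eta=\theta\eps$ with $\theta\le c_\sigma/C$. Finally we require $\eps_0\le\theta$, so that $\delta\le\eta$.

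Thus $\underline u\le u$ near the lateral boundary of $\cC_{r_1}$, and both functions vanish for very negative times. By \Cref{lem:comparison}, $\underline u\le u$ in $\cC_{r_1}$. This is the first alternative, with $r_0=r_1/2$.

If instead $w=u_+-u$, the first step gives $u\le\tau_{s+(1-c_\sigma)\eps}\bar u$ in $G_\sigma$. We then use the supersolution $(1-A\eta)\bar u(t+s+\eps-\eta\psi(x),x)$ and the second inequality in \eqref{eq:cost}, and obtain the second alternative.
\end{proof}

\begin{lemma}\label{lem:holder}
There are $\beta,r_*,\eps_1,C>0$, depending only on $\Lambda$, with the following property. Let $0<\eps\le\eps_1$, let $\bar u$ be a $\Lambda$-front with defect $\eps_1\eps$, and let $u$ be a solution in $\cC_1$ with $\tau_{-\eps}\bar u\le u\le\tau_\eps\bar u$. Then there is $\phi$ with $|\phi|\le1$ and $\|\phi\|_{C^\beta(\mathbb R^{d+1})}\le C$ such that
\begin{equation}\label{eq:shift}
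\bar u(t+\eps\phi(t,x)-C\eps^{1+\beta},x)\le u(t,x)\le\bar u(t+\eps\phi(t,x)+C\eps^{1+\beta},x)\qquad\text{in }\cC_{r_*}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z_0$ be a point of $\{\rho=0\}$ with $|z_0|\le1/2$. We rescale by $r_0^j/2$ at $z_0$ and apply \Cref{lem:oscillation} for $j=0,1,\dots$ At step $j$ the rescaled gap is $4\eps((1-\theta)/r_0)^j\ge\eps$, so the condition on the defect is preserved. The rescaled shifts are at most $2\eps r_0^{-j}$, so we can continue while $4\eps r_0^{-j}\le\eps_0$. Hence there are $\beta\in(0,\beta_0]$ and $C_3\geq 4$ such that, for each $r\in[C_3\eps,\frac12]$, there is $s\in[-\eps,\eps]$ with
\begin{equation}\label{eq:boundary holder}
\tau_s\bar u\le u\le\tau_{s+C\eps r^\beta}\bar u\qquad\text{in }\cC_r(z_0).
\end{equation}

Take $r_*$ small. On $G=\cC_{2r_*}\cap\{\rho\ge C_3\eps\}$ we define $\phi\in[-1,1]$ by $u(t,x)=\bar u(t+\eps\phi,x)$. Let $z=(t,x)$ and $z'$ belong to $G$, with $r=\rho(z)\ge\rho(z')$, and let $z_0=(\bar T(x),x)$. We claim that $|\phi(z)-\phi(z')|\le C|z-z'|^\beta$.

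If $|z-z'|\ge cr$, this follows from \eqref{eq:boundary holder} with radius $C|z-z'|$, or from $|\phi|\le 1$ if this radius exceeds $\frac12$. Otherwise, take $s$ from \eqref{eq:boundary holder} with radius $2r$, and rescale $w=u-\tau_s\bar u$ by $r$ at $z_0$. In a neighbourhood of fixed size of the rescaled point $z$, the right-hand side in \Cref{lem:interior}(i) is at most $C\eps r^{\beta-1}$, and therefore so is $\|w\|_{C^\beta}$. There $\partial_t\bar u$ is Lipschitz and bounded below, so $(\eps\phi-s)/r$ obeys the same bound. Scaling back gives the claim.

We extend $\phi$ to $\mathbb R^{d+1}$ with the same bounds. In $G$, \eqref{eq:shift} holds by definition. Where $-\eps\le\rho<C_3\eps$, it follows from \eqref{eq:boundary holder} with $r=2C_3\eps$, because that cylinder contains the point $(\bar T(x)+C_3\eps,x)\in G$. Where $\rho<-\eps$, both $u$ and the lower bound vanish.
\end{proof}

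\subsection{Rigidity of travelling waves}

\begin{theorem}\label{thm:liouville}
Let $u$ be a solution in $\mathbb R\times\Rd$ that is non-decreasing in $t$. Let $T$ be Lipschitz in $\Rd$, with $T(0)=0$ and $\partial_dT\ge c>0$, and assume that $c\,(t-T(x))_+^\gamma\le u\le C\,(t-T(x))_+^\gamma$. Then $u=\cW_\xi$ for some $\xi\ne0$.
\end{theorem}

\begin{proof}
The hypotheses are invariant under rescaling at points of the free boundary. So it is enough to check \eqref{eq:front} at a point $(t_1,y)$ with $\rho=1$. The upper bounds follow from \Cref{lem:interior}(ii). For the lower bound we apply \Cref{lem:positivity} to $w=(\tau_hu-u)/h$ in a small ball around $y$, with $t_2=t_1-1/4$. We have $\int_{t_2-2}^{t_2}w\,ds\ge u(t_2,\cdot)\ge c$, so $\partial_tu(t_1,y)\ge c$. Thus $u$ and all its rescalings are $\Lambda$-fronts with defect zero, for one value of $\Lambda$.

Since $|\nabla u|\le\Lambda^2\partial_tu$, we can apply \Cref{lem:holder} to the front $u$ and the solution $u(t,x+he_i)$, with $\eps=\Lambda^2h$. Letting $h\to0$, we bound $\partial_iu/\partial_tu$ in $C^\beta(\cC_{r_*}\cap\{u>0\})$. Rescaling by $R$, its seminorm in $\cC_{r_*R}\cap\{u>0\}$ is at most $CR^{-\beta}$. Letting $R\to\infty$, these quotients are constant. Hence $u=f(t-\xi\cdot x)$ and $T=\xi\cdot x$, with $\xi\ne0$.

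Integrating the equation twice gives $|\xi|^2f^m=I_{2-\alpha}f$. We finish by homogeneity, as in the uniqueness proof of \cite{GPV}. Let $A_+$ and $A_-$ be the supremum and the infimum of $f(\rho)/\rho^\gamma$ over $\rho>0$. Since $I_{2-\alpha}\rho_+^\gamma=\kappa\rho_+^{m\gamma}$, we get $|\xi|^2A_+^m\le\kappa A_+$ and $|\xi|^2A_-^m\ge\kappa A_-$. So $A_+^{m-1}=A_-^{m-1}=\kappa|\xi|^{-2}$.
\end{proof}

\section{Flat solutions. Proof of \Cref{thm:flat}}\label{sec:flat}

We approximate the free boundary by polynomials of any degree. We denote by $\cP_n$ the polynomials in $x$ of degree at most $n$, and by $\|\cdot\|$ the largest absolute value of the coefficients.

\subsection{Approximate solutions with a given free boundary}

For $j\ge-1$ let
\[
\kappa_j=\frac{\Gamma(\gamma+j+1)}{\Gamma(\gamma+j+3-\alpha)}=\frac1{\Gamma(2-\alpha)}\int_0^1s^{\gamma+j}(1-s)^{1-\alpha}\,ds .
\]
This sequence is strictly decreasing, with $\kappa_{-1}=m\kappa$ and $\kappa_0=\kappa$. Let $P$ be smooth with $\nabla P\ne0$, and let $\rho=t-P(x)$. For $n\ge1$ we look for
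\[
\cU_P=\cU_P^n=\rho_+^\gamma\sum_{j=0}^nb_j(x)\rho^j .
\]
We expand $\cN\cU_P$ in powers of $\rho$ using \eqref{eq:power}. The coefficient of $\rho^{\gamma-\alpha}$ vanishes if $b_0^{m-1}|\nabla P|^2=\kappa$. For $1\le j\le n$, the coefficient of $\rho^{\gamma-\alpha+j}$ is then
\[
(m\gamma+j)(m\gamma+j-1)(\kappa_j-m\kappa)\,b_j+\text{terms that depend only on $P$ and }b_0,\dots,b_{j-1}.
\]
Since $\kappa_j<m\kappa$, there is exactly one choice of $b_1,\dots,b_n$ such that
\begin{equation}\label{eq:approximate}
\cN\cU_P=\rho_+^{\gamma-\alpha+n+1}E_P(\rho,x),
\end{equation}
with $E_P$ smooth as long as $\sum b_j\rho^j>0$. Each $b_j(x)$ is a smooth function of finitely many derivatives of $\nabla P$ at $x$, and does not depend on $n$. By uniqueness, the construction commutes with translations, rotations and \eqref{eq:scaling}. In particular, $\cU_{P-s}=\tau_s\cU_P$ and $\cU_{\xi\cdot x}=\cW_\xi$. If $P\in\cP_n$ is close to $x_d$ and $P(0)=0$, then $\cU_P$ is a $\Lambda$-front with $\Lambda=\Lambda(d,m,\alpha)$.

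\subsection{The linearised equation}

Let now $\rho=t-x_d$. The function $\phi\,\partial_t\cW$ solves the equation linearised at $\cW$ if and only if
\begin{equation}\label{eq:linear}
\D(\rho_+^{\gamma-1}\phi)=m\kappa\,\Delta(\rho_+^{m\gamma-1}\phi).
\end{equation}
We require this in the sense of distributions across $\{\rho=0\}$, which encodes the boundary condition. In this subsection we use $(\rho,x)$ as independent variables. Then $\D$ acts in $\rho$, and $\Delta$ becomes $\partial_\rho^2-2\partial_\rho\partial_d+\Delta_x$. The equation is invariant under translations in $x$ and under dilations.

Assume that $\phi$ and all its $x$-derivatives are continuous for $\rho\ge0$. We integrate \eqref{eq:linear} twice in $\rho$ and divide by $m\kappa\rho^{m\gamma-1}$. We obtain the equivalent equation
\begin{equation}\label{eq:volterra}
\phi-\Pi\phi=\mathcal G\phi,
\end{equation}
where, with $B$ the beta function,
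\begin{align*}
\Pi\phi(\rho,x)&=\frac1{B(\gamma,2-\alpha)}\int_0^1s^{\gamma-1}(1-s)^{1-\alpha}\phi(s\rho,x)\,ds,\\
\mathcal G\phi(\rho,x)&=\int_0^1s^{m\gamma-1}\big(2\rho\,\partial_d\phi(s\rho,x)-\rho^2(1-s)\Delta_x\phi(s\rho,x)\big)\,ds .
\end{align*}
We have $\Pi\rho^j=(\kappa_{j-1}/\kappa_{-1})\rho^j$, and this factor is at most $1/m$ for $j\ge1$. Hence, in an expansion of a solution in powers of $\rho$, every coefficient is determined by the previous ones. For $q\in\cP_n$ this gives a unique polynomial solution $\phi_q$ with $\phi_q(0,x)=q(x)$. Its total degree is at most $n$, because $\Pi$ and $\mathcal G$ preserve the degree of homogeneity.

For $q\in\cP_n$, the derivative of $\cU^n_{x_d-\eps q}$ at $\eps=0$ has the form $\tilde\phi\,\partial_t\cW$. Here $\tilde\phi$ is a polynomial of degree at most $n+1$ in $\rho$, and $\tilde\phi(0,x)=q$. By \eqref{eq:approximate} and $E_{x_d}=0$, it solves \eqref{eq:linear} for $\rho>0$ up to an error $O(\rho^{\gamma-\alpha+n+1})$. This determines its coefficients up to order $n+1$ by the same recursion. So $\tilde\phi=\phi_q$ and the error vanishes. In other words,
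\begin{equation}\label{eq:derivative}
\frac{d}{d\eps}\,\cU_{x_d-\eps q}\Big|_{\eps=0}=\phi_q\,\partial_t\cW,\qquad\text{and}\qquad|E_P|\le C\|P-x_d\|^2
\end{equation}
on bounded sets, for $P\in\cP_n$ close to $x_d$.

\begin{lemma}\label{lem:linear}
Let $\phi$ be a continuous function on $\cC_r\cap\{\rho\ge0\}$ that solves \eqref{eq:linear} in $\cC_r$, with $|\phi|\le1$. For every $n\ge1$ there is $q\in\cP_n$ such that
\[
\|q\|\le C,\qquad|\phi-\phi_q|\le C(\rho+|x|)^{n+1},\qquad\text{with }C=C(n,r).
\]
\end{lemma}

\begin{proof}
It is enough to bound $\phi$ in $C^{n+2}$ in a neighbourhood of the origin that depends only on $n$ and $r$. Indeed, by homogeneity its Taylor polynomial of degree $n$ then solves \eqref{eq:volterra}. After a mollification in $x$ we may assume that all $x$-derivatives of $\phi$ are continuous, provided our bounds do not depend on the mollification.

\textbf{Derivatives in $\rho$.}
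For $l\ge1$ we have $\|\partial_\rho^l\Pi f\|_\infty\le m^{-1}\|\partial_\rho^lf\|_\infty$. It follows that $\Pi^if\to f(0,x)$ for every continuous $f$. So \eqref{eq:volterra} gives
\[
\phi=\phi(0,x)+\sum_{i\ge0}\Pi^i\mathcal G\phi .
\]
The derivative in $\rho$ of $\rho\int_0^1s^\sigma f(s\rho)\,ds$ is $f(\rho)-\sigma\int_0^1s^\sigma f(s\rho)\,ds$. Hence $\mathcal G$ gains one derivative in $\rho$ at the cost of two in $x$. Since $\mathcal G\phi(0,x)=0$, the series can be differentiated term by term. By induction, $\phi$ is smooth up to $\rho=0$, and each of its derivatives is bounded in terms of finitely many $x$-derivatives.

\textbf{Derivatives in $x$.}
We claim that every smooth solution in $\cC_3$ satisfies
\begin{equation}\label{eq:linear holder}
\|\phi\|_{C^\beta(\cC_{r_*}\cap\{\rho\ge0\})}\le C\|\phi\|_\infty .
\end{equation}
Constants solve \eqref{eq:linear}, so we may assume that $\phi(0,0)=0$ and $|\phi|\le1/4$. We extend $\phi$ smoothly to $\rho<0$, with $|\phi|\le1/2$, and set
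\[
\bar u=\kappa^{\frac1{m-1}}(\rho+\eps\phi)_+^\gamma .
\]
For small $\eps$ this is a $\Lambda$-front with $\Lambda=\Lambda(d,m,\alpha)$. By the implicit function theorem, $\partial_t\bar u=(t-T_\eps(x))_+^{\gamma-1}g_\eps(t,x)$, where $T_\eps$ and $g_\eps$ are smooth in $(\eps,t,x)$. Hence
\[
\D\bar u=\frac{(t-T_\eps)_+^{\gamma-\alpha}}{\Gamma(1-\alpha)}\int_0^1(1-s)^{-\alpha}s^{\gamma-1}g_\eps(T_\eps+s(t-T_\eps),x)\,ds .
\]
Computing also $\Delta\bar u^m$, we get $\cN\bar u=(t-T_\eps)_+^{\gamma-\alpha}E(\eps,t,x)$ with $E$ smooth. For $\eps=0$ and $\rho\ge0$ we have $E=0$, and $\partial_\eps E=0$ by \eqref{eq:linear}. So $\bar u$ has defect $O(\eps^2)$. Moreover, $\cW(t,x)=\bar u(t-\eps\phi+O(\eps^2),x)$. We apply \Cref{lem:holder} with $u=\cW$ and let $\eps\to0$. This proves \eqref{eq:linear holder}.

Incremental quotients of $\phi$ in $x$ also solve \eqref{eq:linear}. Applying \eqref{eq:linear holder} and \cite[Lemma 5.6]{CC} finitely many times, on smaller cylinders, we bound the $x$-derivatives of any fixed order near the origin.
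\end{proof}

\subsection{Improvement of flatness}

Fix $n\ge1$. We say that $u$ is \emph{$(P,\eps)$-flat at scale $r$} if
\[
\tau_{-\eps r}\,\cU^n_P\le u\le\tau_{\eps r}\,\cU^n_P\qquad\text{in }(-\infty,P(0)+r)\times B_r .
\]

\begin{lemma}\label{lem:improvement}
There are $\vartheta\in(0,\frac14)$, $\bar\eps>0$ and $C>0$, depending on $n$, with the following property. Let $0<\eps\le\bar\eps$. Let $P\in\cP_n$ satisfy $P(0)=0$ and $\|P-x_d\|\le\bar\eps$, and assume that $\cU_P$ has defect $\bar\eps\eps$. If a solution $u$ in $\cC_1$ is $(P,\eps)$-flat at scale $1$, then it is $(P-\eps q,\eps\vartheta^{n-1/2})$-flat at scale $\vartheta$, for some $q\in\cP_n$ with $\|q\|\le C$.
\end{lemma}

\begin{proof}
The constants $\vartheta$ and $C$ are fixed below, from \Cref{lem:linear} alone. Assume that the statement fails for $u_i,P_i,\eps_i$ with $\bar\eps=1/i$. By \Cref{lem:holder}, along a subsequence there is a H\"older continuous $\phi$ with $|\phi|\le1$ such that
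\begin{equation}\label{eq:limit shift}
u_i(t,x)=\cU_{P_i}\big(t+\eps_i(\phi(t,x)+o(1)),x\big)\qquad\text{uniformly in }\cC_{r_*}.
\end{equation}
Hence, for $\rho=t-x_d\ne0$,
\[
\frac{u_i-\cU_{P_i}}{\eps_i}\to\phi\,\partial_t\cW,\qquad\frac{u_i^m-\cU_{P_i}^m}{\eps_i}\to\phi\,\partial_t\cW^m .
\]
The first quotient is bounded in absolute value by $(\tau_{\eps_i}\cU_{P_i}-\tau_{-\eps_i}\cU_{P_i})/\eps_i$, whose integral over $\{|\rho|<\sigma\}$ is at most $C(\sigma+o(1))^\gamma$. The second is bounded by a multiple of the first. So both converge in $L^1$. Since $\cN\cU_{P_i}/\eps_i\to0$ in $L^1$, the function $\phi$ solves \eqref{eq:linear} in $\cC_{r_*}$.

Let $q$ be given by \Cref{lem:linear}. The function $\cU_P^{1/\gamma}$ is the positive part of a function that is smooth in $(P,t,x)$ and has a positive time derivative. So \eqref{eq:derivative} and \eqref{eq:limit shift} give
\[
u_i(t,x)=\cU_{P_i-\eps_iq}\big(t+\eps_i(\phi-\phi_q+o(1)),x\big).
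\]
All the functions involved vanish unless $\rho\ge-o(1)$. In this part of $\cC_{2\vartheta}$ we have $|\phi-\phi_q|\le C\vartheta^{n+1}+o(1)$. If we fix $\vartheta<r_*/2$ with $C\vartheta^{n+1}\le\frac12\vartheta^{n+1/2}$, the conclusion holds for large $i$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:iteration}
There are $\eta_n,C>0$, depending on $n$, with the following property. If a solution $u$ in $\cC_1$ is $(x_d,\eta)$-flat at scale $1$, with $0<\eta\le\eta_n$, then there is $P\in\cP_n$ with $\|P-x_d\|\le C\eta$ such that $u$ is $(P,C\eta r^{n-1/2})$-flat at every scale $r\le1/2$.
\end{lemma}

\begin{proof}
Let $r_j=\vartheta^j$ and $P_0=x_d$. We construct
\[
P_{j+1}(x)=P_j(x)-\eta\,r_j^{n+1/2}q_j(x/r_j),\qquad q_j\in\cP_n,\quad\|q_j\|\le C,
\]
so that $u$ is $(P_j,\eta r_j^{n-1/2})$-flat at scale $r_j$. Assume this has been done up to $P_j$. Summing the increments gives $\|P_j-x_d\|\le C\eta$. We rescale by $r_j$ at $(P_j(0),0)$. The new polynomial $(P_j(r_jx)-P_j(0))/r_j$ is within $C\eta$ of $x_d$. By \eqref{eq:approximate} and \eqref{eq:derivative}, the corresponding front has defect $C\eta^2r_j^{n+1}$. This is less than $\bar\eps\eta r_j^{n-1/2}$ if $\eta_n$ is small. So \Cref{lem:improvement} provides $q_j$.

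Let $P=\lim P_j$. The polynomial $(P-P_j)(r_jx)/r_j$ has norm at most $C\eta r_j^{n-1/2}$. By the smooth dependence of $\cU_P^{1/\gamma}$ on $P$, we can replace $P_j$ by $P$ at the cost of a constant factor in the flatness.
\end{proof}

\subsection{Proof of \Cref{thm:flat}}

\paragraph{Smoothness of the free boundary.}
Let $x_0\in B_{1/2}$. We rescale by $1/4$ at $((x_0)_d,x_0)$ and apply \Cref{lem:iteration} with $n=1$. This fixes $\eps_*$. We find that, around $z_0=(T(x_0),x_0)$ and at each small scale $r$, the solution is $C\eps_*r^{1/2}$-flat with respect to a travelling wave whose slope is close to $e_d$. In particular, $u$ is comparable to $\rho_+^\gamma$ near the free boundary, where now $\rho=t-T(x)$.

Given $n$, this flatness is as small as we wish at a scale that does not depend on $x_0$. We normalise the slope to $e_d$ by a rotation and \eqref{eq:scaling}, and apply \Cref{lem:iteration} with this $n$. We obtain $P_{x_0}\in\cP_n$, with uniformly bounded coefficients, such that for all $r\le r_n$
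\begin{equation}\label{eq:all orders}
\tau_{-Cr^{n+1/2}}\,\cU^n_{P_{x_0}}\le u\le\tau_{Cr^{n+1/2}}\,\cU^n_{P_{x_0}}\qquad\text{in }\cC_r(z_0).
\end{equation}
By \eqref{eq:T}, this gives $|T(x)-P_{x_0}(x)|\le C|x-x_0|^{n+1/2}$, uniformly in $x_0$. By Campanato's characterisation of H\"older spaces, $T\in C^{n,1/2}$ and $P_{x_0}$ is its Taylor polynomial at $x_0$. So $T\in C^\infty(B_{1/2})$, and $\nabla T\neq0$.

\paragraph{Smoothness of $F$.}
Fix $N$ and take $n$ much larger. Then $b_0,\dots,b_N$ take the same values at $x_0$ for $P_{x_0}$ and for $T$. Evaluating \eqref{eq:all orders} at $x=x_0$ with $r=2\rho$, we get
\begin{equation}\label{eq:remainder}
R_N\coloneqq u-\cU^N_T=O(\rho_+^{\gamma+N+1}).
\end{equation}

We claim that, locally near the free boundary, every derivative $\partial_t^i\partial_x^\nu u$ exists for $\rho>0$ and is bounded by some negative power of $\rho$. For $|\nu|\le1$ this is \Cref{lem:interior}(ii), after rescaling. Assume that it holds for $|\nu|\le j$ and all $i$. Then it holds for $R_N$, with exponents independent of $N$. We interpolate with \eqref{eq:remainder} on balls of radius $c\rho$, first in $t$ and then in $x$. For fixed $i$ and large $N$, the $C^{j-1,1/2}$ norm in $x$ of $\partial_t^{i+1}R_N$ on these balls is $O(\rho)$. Hence $\partial_t^{i+1}R_N$ is bounded in $C^{j-1,1/2}_x$ across the free boundary, and so is $\partial_t^i\D R_N=I_{1-\alpha}\partial_t^{i+1}R_N$. The function $\D\cU_T^N$ is explicit by \eqref{eq:power}. Schauder estimates for
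\[
\Delta\partial_t^iu^m=\partial_t^i\D\cU^N_T+\partial_t^i\D R_N
\]
on balls of radius $c\rho$ give the claim for $|\nu|\le j+1$.

Interpolating once more, the derivatives of $\rho^{-\gamma}R_N$ up to any fixed order are bounded if $N$ is large. Therefore $F=\rho^{-\gamma}u$ is $C^\infty$ up to $\rho=0$, and it has a smooth extension. On the free boundary $F=b_0$, which gives \eqref{eq:structure}. \qed

\section{Regularity for the Cauchy problem}\label{sec:regular}

\subsection{Blow-up at the free boundary. Proof of \Cref{thm:regular}}

Let $u$ be the solution of \eqref{eq:main} and $x_0\in\Omega$. Let $u_r$ be its rescaling by $r$ at $(T(x_0),x_0)$. The arrival time of $u_r$ is $T_r(x)=(T(x_0+rx)-T(x_0))/r$.

\begin{lemma}\label{lem:criterion}
Assume that $T_r\to T_0$ locally uniformly along a sequence $r\to0$, and that $e\cdot\nabla T_0\ge c_0>0$ a.e.\ for some unit vector $e$. Then $T$ is $C^\infty$ near $x_0$, and \eqref{eq:structure} holds near $(T(x_0),x_0)$.
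\end{lemma}

\begin{proof}
Let $z=(t,x)$ satisfy $\rho\coloneqq t-T_0(x)>0$. By \eqref{eq:cone}, for small $r$ we have
\[
u_r\ge\tfrac12u_r(z)\qquad\text{in }(t+2\ell\rho,\ t+(2\ell+1)\rho)\times B_{2\rho}(x).
\]
If $\rho^\alpha(u_r(z)/2)^{m-1}\ge C_N\rho^2$, then \Cref{lem:barriers}(ii) gives $T_r\le T_0(x)+(2\ell+2)\rho$ in $B_{N\rho}(x)$. We fix $N>1$ with $c_0N>2\ell+3$, so this is false for small $r$. Hence $u_r\le C\rho^\gamma$ on each compact subset of $\{\rho>0\}$ for small $r$, with $C$ independent of the subset. By \eqref{eq:nondegenerate}, also $u_r\ge c(t-T_r)_+^\gamma$.

By \Cref{lem:interior}(ii), a subsequence converges locally uniformly in $\{\rho>0\}$. Since $(T(x_0)+rt)^ku_r$ is non-decreasing in $t$, for each $\sigma>0$ we have $u_r\le C\sigma^\gamma$ on bounded subsets of $\{\rho\le\sigma\}$ when $r$ is small. So the convergence is locally uniform in $\mathbb R\times\Rd$. The limit is non-decreasing in $t$ and comparable to $\rho_+^\gamma$. It is therefore admissible, and it is a solution. By \Cref{thm:liouville} it equals $\cW_\xi$, and $T_0=\xi\cdot x$.

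After a rotation and \eqref{eq:scaling} we may assume that $\xi=e_d$. Then $u_r\to\cW$ uniformly in $\cC_1$ and $T_r\to x_d$ uniformly in $B_1$. These two facts give $\tau_{-\eps_*}\cW\le u_r\le\tau_{\eps_*}\cW$ in $\cC_1$ for small $r$. We conclude by \Cref{thm:flat}.
\end{proof}

If $x_0\in\cR$, the lemma applies with $T_0=\nabla T(x_0)\cdot x$. So $\cR$ is open, $T\in C^\infty(\cR)$, and \eqref{eq:structure} holds. By \Cref{thm:lipschitz} and Rademacher's theorem, $\nabla T=0$ a.e.\ in $\Omega\setminus\cR$. Since $T$ has no local minima, it is not constant on any ball, so $\cR$ is dense. Lastly, the coarea formula gives
\[
\int_0^\infty\mathcal H^{d-1}(\Sigma(t)\setminus\cR)\,dt=\int_{\Omega\setminus\cR}|\nabla T|\,dx=0 .
\]
This proves \Cref{thm:regular}. \qed

\subsection{An upper bound for the speed. Proof of \Cref{thm:eventual}}

Let $K\subset B_R$ and $\max_{\partial B_R}T<t_0<S$. We work again with $u=u_n$ for large $n$, in the region $|x|\ge R$. There $u_{0,n}=1/n$, and $Y\ge\frac2{m-1}u$ by \Cref{lem:approx}(ii).

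\paragraph{Comparison of the two generators.}
For $t>0$ let
\[
Jw(t)=c_\alpha\int_{-\infty}^t\frac{t-s_+}{(t-s)^{1+\alpha}}\,w(s)\,ds ,
\]
so that $\cL(t_+w)=t\cL w+Jw$ by \eqref{eq:product}. Writing $s=t-(t-s)$ and integrating by parts, we get
\[
J(t\partial_tu)=\alpha I_{1-\alpha}(t\partial_tu)=\alpha t\,\D u-\alpha(1-\alpha)I_{1-\alpha}(u-1/n)\le\alpha t\,\D u .
\]
Since $Z>0$ and $(t-t_0)_+-(s-t_0)_+\le t-s_+$ for $s<t$, it follows that
\[
\cL((t-t_0)_+Z)\le JZ\le\alpha t\,\D u+kJu .
\]
On the other hand, \eqref{eq:generators} gives $\cL(kt_+u)=-\alpha t\,\D u+kJu$. Hence $\Theta=(t-t_0)_+Z+kt_+u$ satisfies
\[
\cL\Theta\le2kJu\le\alpha JY=\alpha\,\cL((1+t_+)Y).
\]

We check the boundary data. For $t\le0$ we have $\Theta=0$. For large $|x|$ we have $\Theta\le Cu$ by \Cref{lem:approx}(i). By \eqref{eq:cone} and the convergence of $u_n$, the functions $u_n$ are bounded below near $[t_0,S]\times\partial B_R$, uniformly in $n$. So \Cref{lem:interior}(ii) gives $\Theta\le Cu$ on $[0,S]\times\partial B_R$. By \Cref{lem:comparison} in large annuli, $\Theta\le M(1+t_+)Y$ for some $M\ge\alpha$ independent of $n$. Thus, for every $t_1\in(t_0,S)$,
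\[
\partial_tu_n\le C\,(u_n-x\cdot\nabla u_n)\qquad\text{for }t_1\le t\le S,\ |x|\ge R .
\]

\paragraph{Conclusion.}
The last inequality says that $s\mapsto e^{-Cs}u_n(t+s,e^{Cs}x)$ is non-increasing. The same holds for $u$. So $T(e^{Cs}x)\ge T(x)+s$ whenever $|x|>R$ and $t_1<T(x)<T(x)+s<S$. Hence $x\cdot\nabla T\ge1/C$ a.e.\ in $\{|x|>R,\ t_1<T<S\}$.

Let $|x_0|>R$ and $T(x_0)>\max_{\partial B_R}T$. We choose $t_0<t_1<T(x_0)<S$. Since $T$ is locally Lipschitz, a subsequence of $T_r$ converges, and its limit satisfies $x_0\cdot\nabla T_0\ge1/C$. By \Cref{lem:criterion}, $x_0\in\cR$ and $x_0\cdot\nabla T(x_0)>0$.

In particular this holds on $\{T>t_R\}$. Since $T\to\infty$ as $|x|\to\infty$, each ray from the origin meets $\Sigma(t)$ exactly once when $t>t_R$. The implicit function theorem gives the function $\mathsf r$. For such $t$ we have $u(t)>0$ in $\overline{B_R}\setminus K$. By \eqref{eq:baiocchi} and the monotonicity of $t^ku$, the function $u(t)$ cannot vanish on an open ball that meets $K$. So $\Sigma(t)$ is the whole boundary of $\supp u(t)$. This proves the first statement.

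\paragraph{Dimension one.}
We may assume that $\max K=0$. By \Cref{lem:approx}(ii), $T$ is non-decreasing in $(0,\infty)$. Since it has no local minima, it is strictly increasing. For any $R>0$ the comparison above works in the half-line $x\ge R$, with $t_0>T(R)$. Hence every $x_0>R$ is regular. The other half-line is treated in the same way. \qed

\section{Extensions and open problems}

\paragraph{The singular set.}
We have shown that $\Omega\setminus\cR$ is relatively closed and nowhere dense, and that it is $\mathcal H^{d-1}$-negligible at almost every time. We have not estimated its dimension. It would be interesting to construct the analogues of the focusing solutions of \cite{AG}.

\paragraph{Early times in higher dimension.}
For $d\ge2$ we do not know whether every point outside the convex hull of $K$ is regular. By \Cref{lem:criterion} and \Cref{lem:approx}(ii), a local upper bound for the speed would be enough.

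\paragraph{Waiting times.}
Our estimates hold outside $K$. \Cref{lem:barriers} does not describe how an interface starts to move, and we leave this question open.

\paragraph{Analyticity and the limit $\alpha\to1$.}
We have not tracked how the constants depend on $n$ or on $\alpha$. In view of \cite{Angenent}, it is natural to ask whether $T$ is analytic in $\cR$, and whether the regular fronts converge smoothly to the classical ones.

\end{document}
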